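\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.4cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bg}{\mathbf{g}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Small data regularity up to contact]{Small Data Regularity, Uniformly up to Contact, for Three-Dimensional Incompressible Fluid-Rigid Body Problems}
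\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider finitely many smooth rigid bodies moving in a three-dimensional Navier--Stokes fluid with no-slip conditions. We prove a scale invariant estimate for small data, with a threshold and a constant which depend neither on the distances between the solids nor on their number. It follows that the strong solution can end only by a collision. It is global for any finite family of balls in the whole space, and for a ball of small apparent weight sinking in a spherical container. For arbitrary smooth shapes we construct a global weak solution which has no singular point in the fluid before, at or after collisions. The proofs rest on maximal regularity in an infinite layer, which prevents the energy from concentrating inside a narrow gap.
\end{abstract}

\maketitle

\section{Introduction and main results}

This work concerns the regularity of a viscous flow around rigid bodies which come arbitrarily close to each other or to a wall. Maity and Tucsnak \cite[Theorem 1.4]{MT} deduced from the maximal $L^p$-$L^q$ regularity of the fluid-structure operator that small data give global strong solutions. Their threshold depends on the initial fluid domain, and it is chosen so that the body keeps at least half of its initial distance to the wall. We show that no such restriction is needed for the fluid to stay regular.

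We begin with the free boundary system. Let $\Omega$ be either $\R^3$ or a bounded domain with $C^\infty$ boundary. At time $t$ the bodies occupy pairwise disjoint bounded $C^\infty$ domains $S_1(t),\dots,S_N(t)\subset\Omega$. We set $S_0=\R^3\setminus\overline\Omega$ and call $S_0,\dots,S_N$ the \emph{solids}, omitting $S_0$ if it is empty. The fluid fills $F(t)=\R^3\setminus\bigcup_i\overline{S_i(t)}$. The smallest distance between two solids is denoted by $d(t)$, and the configuration is \emph{separated} if $d(t)>0$.

We choose the units so that the density and the viscosity of the fluid equal $1$ and the following condition holds.
\begin{itemize}
\item[(H)] Take any boundary point of a solid as the origin, and the outward normal there as $e_3$. In the cylinder $\{|x'|<1,\ |x_3|<1\}$ the solid is a set $\{x_3<g(x')\}$ with $|\nabla^2g|\leqslant1$ and $|\nabla^3g|\leqslant 1$.
\end{itemize}
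Condition (H) involves each shape separately and says nothing about the positions. It holds as soon as the unit of length is small enough.

The body $S_i$ has constant density $\rho_i>0$, mass $m_i$, inertia tensor $J_i(t)$, centre of mass $a_i(t)$ and angular velocity $\omega_i(t)$. The equations are
\begin{equation}\label{sys}
\begin{aligned}
&\partial_tu+(u\cdot\nabla)u-\dv\sigma(u,\pi)=0,\qquad \dv u=0 &&\text{in }F(t),\\
&u=0\ \text{ on }\partial\Omega,\qquad u=a_i'+\omega_i\times(x-a_i) &&\text{on }\partial S_i(t),\\
&m_ia_i''=-\int_{\partial S_i(t)}\sigma(u,\pi)n+(m_i-|S_i|)\bg, &&1\leqslant i\leqslant N,\\
&(J_i\omega_i)'=-\int_{\partial S_i(t)}(x-a_i)\times\sigma(u,\pi)n, &&1\leqslant i\leqslant N.
\end{aligned}
\end{equation}
Here $\sigma(u,\pi)=2\DD u-\pi I_3$, $\DD u$ is the symmetric gradient and $n$ points into the body. The constant vector $\bg$ is gravity, and we take $\bg=0$ if $\Omega=\R^3$. We extend $u$ to $\R^3$ by the velocities of the solids. The density $\rho$ equals $\rho_i$ in $S_i(t)$ for $i\geqslant1$, and $1$ elsewhere. The initial velocity $u_0$ belongs to $V(0)$, where
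\[
V(t)=\{v\in H^1(\R^3)^3\mid \dv v=0,\ v=0\text{ in }S_0,\ \DD v=0\text{ in each }S_i(t)\}.
\]

\begin{definition}
A solution of \eqref{sys} is \emph{strong} on $[0,T]$ if $d>0$ on $[0,T]$, $a_i'$ and $\omega_i$ belong to $H^1(0,T)$, $u\in C([0,T];H^1(\R^3))$, and $\partial_tu$, $\nabla^2u$, $\nabla\pi$ are square integrable over the space-time region occupied by the fluid.
\end{definition}

A separated initial state gives a unique maximal strong solution, defined on an interval $[0,T_*)$; see Proposition \ref{p:local}. Its energy $E(t)=\frac12\int\rho|u|^2$ satisfies
\begin{equation}\label{energy}
E(t)+2\int_0^t\!\!\int|\DD u|^2=E(0)+\sum_{i=1}^N(m_i-|S_i|)\,\bg\cdot(a_i(t)-a_i(0)).
\end{equation}

Strong solutions were constructed in \cite{DE,T,CT,GGH,MT}. In a container, the global results \cite{T,MT} keep the body at a fixed distance from the wall. The results \cite{CT,EMT} deal with a single body in $\R^3$, where no gap exists. The Prodi--Serrin criteria of \cite{MNR,GP} are subject to the same restrictions. Thus none of these covers a body settling on the bottom, however light, and none gives a threshold valid for closely packed bodies. Near contact, what is available is of a different nature: global weak solutions \cite{SST,F}, theorems on the absence or occurrence of collisions \cite{H,HT1,HT2,Sa,HS}, and pointwise estimates for steady flows in gaps of prescribed shape \cite{LXZ,LZ}. We are not aware of an earlier regularity estimate for the three-dimensional evolution problem which is uniform as $d\to0$.

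We measure the data by
\begin{equation}\label{eps}
\eps=\|u_0\|_{L^5(\R^3)}+\Big(\frac{2(E(0)+W)}{\min\{1,\rho_1,\dots,\rho_N\}}\Big)^{1/2},\qquad
W=|\bg|\operatorname{diam}(\Omega)\sum_{i=1}^N\big|m_i-|S_i|\big|,
\end{equation}
with $W=0$ if $\bg=0$. The local length scale of the configuration is
\[
h(t,x)=\max\{r\in[0,1]\mid\text{the open ball }B(x,r)\text{ meets at most one solid at time }t\}.
\]
In a narrow gap $h$ is comparable to the width of the gap, and it vanishes only at contact points. For $z=(t,x)$ we write $Q_r(z)=(\max\{t-r^2,0\},t)\times B(x,r)$. Our first main result is the following.

\begin{theorem}\label{t:main}
There exist absolute constants $\eps_0>0$ and $C>0$ with the following property. For every $N$, all solids satisfying {\rm(H)}, every separated initial configuration and every $u_0\in V(0)$ with $\eps\leqslant\eps_0$, the maximal strong solution satisfies
\begin{equation}\label{main}
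\|u\|_{L^5(Q_{h(z)/4}(z))}\leqslant C\eps
\end{equation}
for all $z\in(0,T_*)\times\R^3$. Moreover, either $T_*=\infty$, or $d(t)\to0$ as $t\to T_*$.
\end{theorem}

The space-time $L^5$ norm is invariant under the Navier--Stokes scaling. So \eqref{main} says that the Reynolds number based on the local gap width stays small everywhere. The second alternative appears because smooth solids can collide in special geometries \cite{HT2}. When the geometry excludes this, the solution is global.

\begin{theorem}\label{t:balls}
Under the assumptions of Theorem \ref{t:main}, we have $T_*=\infty$ in each of the following cases:
\begin{itemize}
\item[(a)] $\Omega=\R^3$ and all the bodies are balls;
\item[(b)] $\Omega$ is a ball, $N=1$ and the body is a ball, with gravity allowed.
\end{itemize}
\end{theorem}

For general shapes we continue the solution through collisions, in the class of weak solutions used by Feireisl \cite{F}.

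\begin{definition}
Let $\Omega$ be bounded. A \emph{global weak solution} consists of Lipschitz rigid motions which keep the solids disjoint, and of a field $u\in L^\infty(0,\infty;L^2)\cap L^2(0,\infty;H^1)$. For almost every $t$, we require that $u(t)\in V(t)$, that $u(t)$ equals the velocity of $S_i$ in $S_i(t)$, and that \eqref{energy} holds with $\leqslant$. We also require
\begin{equation}\label{weak}
\int_0^\infty\!\!\int\Big(\rho u\cdot(\partial_t\varphi+(u\cdot\nabla)\varphi)-2\DD u:\DD\varphi+(\rho-1)\bg\cdot\varphi\Big)+\int\rho(0)u_0\cdot\varphi(0)=0
\end{equation}
for all solenoidal $\varphi\in C_c^\infty([0,\infty)\times\Omega)^3$ such that $\DD\varphi=0$ in a space-time neighbourhood of the closures of the bodies.
\end{definition}

\begin{theorem}\label{t:weak}
Let $\Omega$ be bounded and let the solids satisfy {\rm(H)}. They may touch at $t=0$. If $u_0\in V(0)$ and $\eps\leqslant\eps_0$, there exists a global weak solution satisfying \eqref{main} for all $z\in(0,\infty)\times\R^3$. In particular, $u$ and all its space derivatives are locally bounded in $\{(t,x)\mid t>0,\ x\in F(t)\}$.
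\end{theorem}

\begin{remark}
No smallness of $\nabla u_0$ is assumed. Nothing is assumed about the contact sets, which may be degenerate points, curves or pieces of surface. We make no claim of uniqueness after a collision.
\end{remark}

Let us explain why the energy can control \eqref{main}. A gap of width $h$ between surfaces of bounded curvature keeps a comparable width over a disc of radius about $\sqrt h$. This part of the gap has volume about $h^2$. If an energy $\eps^2$ is spread evenly over it, the velocity is $\eps/h$ and the Reynolds number is $\eps$. The problem is therefore exactly critical. We must show that the energy is spread evenly, without losing even a logarithm. We do so by estimating differences of $u$ along the gap. These vanish for shear flows, and the convective term is a small multiple of them. This is a large-scale regularity estimate in the spirit of Avellaneda and Lin \cite{AL}. We prove it by duality, as is usual for very weak solutions (see for instance \cite{GP}). Neither the pressure nor the accelerations of the bodies have to be estimated.

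The paper is organized as follows. Section \ref{s:back} states the a priori estimate and collects the tools. Section \ref{s:wall} treats the flow near a single wall. Section \ref{s:gap} treats narrow gaps and completes the a priori estimate. Theorems \ref{t:main} and \ref{t:balls} are proved in Section \ref{s:global}, and Theorem \ref{t:weak} in Section \ref{s:weak}.

\section{Some background on the geometry and on the Stokes system in a layer}\label{s:back}

The three theorems rest on the following estimate, in which Newton's laws play no role.

\begin{theorem}\label{t:apriori}
There exist absolute constants $\eps_1,C>0$ with the following property. Let the solids satisfy {\rm(H)}, and let $u$ be a strong solution on $[0,T]$ of the first two lines of \eqref{sys}. If
\begin{equation}\label{small}
\sup_{0\leqslant t\leqslant T}\|u(t)\|_{L^2(\R^3)}+\|u_0\|_{L^5(\R^3)}\leqslant\eps\leqslant\eps_1,
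\end{equation}
then \eqref{main} holds for all $z\in(0,T]\times\R^3$.
\end{theorem}

Until the end of Section \ref{s:gap} we assume the hypotheses of this theorem, with $\eps_1$ as small as needed. The letters $c$ and $C$ denote positive absolute constants. We use a small parameter $h_0\in(0,1)$, which is fixed in Section \ref{ss:end}. The constants $c,C$ do not depend on it.

\subsection{Geometry of the solids}

\begin{lemma}\label{l:geo}
\begin{itemize}
\item[(1)] In the solids, $|u|+|\nabla u|\leqslant C\eps$. Consequently
\[|h(t,x)-h(s,y)|\leqslant|x-y|+C\eps|t-s|.\]
\item[(2)] If $x_a,x_b$ are boundary points of two different solids, with outward normals $n_a,n_b$, then $|n_a+n_b|^2\leqslant8|x_a-x_b|$.
\item[(3)] A ball of radius $1/40$ meets at most two solids.
\end{itemize}
\end{lemma}

\begin{proof}
By (H), each boundary point has an interior tangent ball of radius $1/2$. Hence each point of a solid lies in a ball of radius $1/2$ contained in that solid. All norms on the rigid fields over such a ball are equivalent, which gives the first claim. The second claim of (1) follows because $h$ is the second smallest of the numbers $\dist(x,S_i(t))$, truncated at $1$.

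The interior balls at $x_a$ and $x_b$ are disjoint, so $\frac12|n_a-n_b|\geqslant1-|x_a-x_b|$. Since $|n_a+n_b|^2=4-|n_a-n_b|^2$, we obtain (2). If a ball of radius $r$ meets three solids, it contains a boundary point of each. Then (2) and the identity $2n_a=(n_a+n_b)+(n_a+n_c)-(n_b+n_c)$ give $2\leqslant12\sqrt r$. This proves (3).
\end{proof}

Let $x_1\in\partial S_i(t_0)$. Take a fixed frame whose origin is close to $x_1$ and whose third axis is close to the normal direction at $x_1$. By (H), Lemma \ref{l:geo}(1) and the implicit function theorem, for $|t-t_0|\leqslant1$ and in a cylinder of absolute size, $S_i(t)$ is the region on one side of a graph $x_3=g(t,x')$, with
\begin{equation}\label{graph}
|\nabla^2g|+|\nabla^3g|\leqslant C,\qquad|\partial_tg|+|\partial_t\nabla g|\leqslant C\eps.
\end{equation}
For the second bound, note that $\partial_tg=u_3-u'\cdot\nabla g$ on the graph.

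We set $h_*=\min\{h,h_0\}$ and
\[
M(s)=\sup\big\{\|u\|_{L^5(Q_{h_*(z)/160}(z))}\ \big|\ z\in(0,s]\times\R^3\big\},\qquad M(0)=0.
\]

\begin{lemma}\label{l:cover}
Let $A\geqslant1$ and $\lambda>0$. Let $K\subset(0,s]\times\R^3$ be measurable, with spatial diameter at most $A\lambda$ and duration at most $A^2\lambda^2$. If $h_*\geqslant\lambda/A$ on $K$, then $\|u\|_{L^5(K)}\leqslant C_AM(s)$.
\end{lemma}

\begin{proof}
Up to a null set, cover $K$ by at most $C_A$ cylinders $Q_r(z_k)$ which meet $K$, with $r=\lambda/(320A)$ and $z_k\in(0,s]\times\R^3$. By Lemma \ref{l:geo}(1), $h_*(z_k)\geqslant\lambda/(2A)=160r$.
\end{proof}

\subsection{Maximal regularity in a layer}

Let $\Sigma=\R^2\times(0,1)$, with points $y=(y',y_3)$, and let $I=(\tau_1,0)$ be a bounded interval. We write $\|\cdot\|_p$ for the norm of $L^p(I\times\Sigma)$. We denote by $\cW$ the space of vector fields in
\[
L^{5/4}(I;W^{2,5/4}(\Sigma))\cap W^{1,5/4}(I;L^{5/4}(\Sigma))
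\]
which vanish on $\partial\Sigma$ and at $\tau=0$.

\begin{proposition}\label{p:layer}
For every $f\in L^{5/4}(I\times\Sigma)^3$ there exist $w\in\cW$ and a pressure $\varpi$ such that
\begin{equation}\label{dual}
-\partial_\tau w-\Delta w+\nabla\varpi=f,\qquad\dv w=0,\qquad\|w\|_{\cW}+\|\nabla\varpi\|_{5/4}\leqslant C\|f\|_{5/4}.
\end{equation}
The constant does not depend on $I$.
\end{proposition}

\begin{proof}
For $1<q<\infty$ the Helmholtz projection is bounded on $L^q(\Sigma)$. The Dirichlet Stokes operator is invertible and has its domain in $W^{2,q}(\Sigma)$ \cite{AW}. It has bounded imaginary powers, with arbitrarily small power angle \cite{Ab}. By the Dore--Venni theorem \cite{DV} it has maximal regularity on the half-line. It remains to reverse time.
\end{proof}

A \emph{cell} is a set $(k_0,k_0+1)\times(k+(0,1)^2)\times(0,1)$ with $k_0\in\mathbb Z$ and $k\in\mathbb Z^2$.

\begin{lemma}\label{l:prod}
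Let $v$ be defined on $I\times\Sigma$, with $L^5$ norm at most $m$ in each cell. Then for $\zeta\in L^5(I\times\Sigma)$ and $\varphi\in\cW$,
\[
\iint|v|\,|\zeta|\,(|\varphi|+|\nabla\varphi|)\leqslant Cm\|\zeta\|_5\|\varphi\|_{\cW}.
\]
Moreover $\|\varphi(\tau_1)\|_{L^{5/4}(\Sigma)}\leqslant C\|\varphi\|_{\cW}$.
\end{lemma}

\begin{proof}
Extend $\varphi$ by zero for $\tau>0$, and tile $(\tau_1,\infty)\times\Sigma$ by time translates $K$ of cells. The parabolic Sobolev inequality \cite[Chapter II, Lemma 3.3]{LSU} bounds $\varphi$ and $\nabla\varphi$ in $L^{5/3}(K)$ by $C\|\varphi\|_{W^{2,1}_{5/4}(K)}$. Apply H\"older's inequality in each $K$ with exponents $5,5,5/3$, and then to the sum over $K$ with exponents $5,5/4$. For the last claim, integrate $\frac{d}{d\tau}\int|\varphi|^{5/4}$ over $I$.
\end{proof}

\section{Local estimate near a single wall}\label{s:wall}

\subsection{Change of variables}

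Fix a time $t_0$, an orthonormal frame with origin $x_1$, and a length $\lambda\leqslant1$. The field $\widetilde u(\tau,\xi)=\lambda u(t_0+\lambda^2\tau,x_1+\lambda\xi)$ solves the same equations in the rescaled fluid domain. Let $I=(\tau_1,0)$ with $\tau_1\geqslant-t_0/\lambda^2$. Let $\cO\subset\Sigma$ be a bounded Lipschitz domain, and put $\Gamma=\partial\cO\cap\partial\Sigma$.

Suppose that $\Phi(\tau,\cdot)$, $\tau\in I$, are diffeomorphisms defined on $\overline\cO$, which map $\cO$ into the rescaled fluid domain and $\Gamma$ into its boundary. We assume that $G=\nabla\Phi$ satisfies
\begin{equation}\label{Phi}
|G-I_3|\leqslant\tfrac12,\qquad|\nabla G|+|\nabla^2G|+|\partial_\tau\Phi|+|\partial_\tau G|\leqslant\mu\leqslant1.
\end{equation}
We put $v=\widetilde u\circ\Phi$ in $I\times\cO$ and $v=0$ elsewhere. We define
\begin{align*}
\cL(\varphi,q)&=-G\partial_\tau\varphi-G\sum_{k,l}(G^{-1}G^{-\top})_{kl}\,\partial_k\partial_l\varphi+(\det G)\,G^{-\top}\nabla q,\\
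\cN\varphi&=G\,(\nabla\varphi)\,G^{-1}.
\end{align*}
The coefficients are smooth functions of $G$. For $G=I_3$, $\cL$ is the operator in \eqref{dual}.

\begin{lemma}\label{l:flat}
Let $\varphi\in\cW$ be solenoidal and let $q\in L^{5/4}(I;W^{1,5/4}(\Sigma))$. If both vanish outside $\cO$, then
\begin{multline}\label{flat}
\Big|\iint v\cdot\cL(\varphi,q)-(v\otimes v):\cN\varphi\Big|\leqslant C\mu\iint\Big(|v|(|\varphi|+|\nabla\varphi|)+|v|^2|\varphi|\Big)\\
+C\eps\lambda\int_I\!\int_\Gamma(|\nabla\varphi|+|q|)+C\int|v(\tau_1)||\varphi(\tau_1)|.
\end{multline}
\end{lemma}

\begin{proof}
Define $\varphi^\sharp\circ\Phi=(\det G)^{-1}G\varphi$ and $q^\sharp\circ\Phi=q$, extended by zero. By Piola's identity $\varphi^\sharp$ is solenoidal. It vanishes on the boundary of the fluid. We multiply the equation for $\widetilde u$ by $\varphi^\sharp$ and move all derivatives onto $\varphi^\sharp$. This is legitimate because $\widetilde u\in L^{10}$ and $\varphi\in L^{5/2}$ in space-time. The pressure disappears. Using also $\dv\widetilde u=0$, we find that
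\[
\iint\widetilde u\cdot(-\partial_\tau\varphi^\sharp-\Delta\varphi^\sharp+\nabla q^\sharp)-(\widetilde u\otimes\widetilde u):\nabla\varphi^\sharp
=\int\widetilde u(\tau_1)\cdot\varphi^\sharp(\tau_1)+\int_I\!\int_{\Phi(\Gamma)}\widetilde u\cdot(q^\sharp n-\partial_n\varphi^\sharp).
\]
On $\Phi(\Gamma)$ we have $|\widetilde u|\leqslant C\eps\lambda$. Now change variables on the left. The terms containing $\nabla G$, $\nabla^2G$, $\partial_\tau\Phi$ or $\partial_\tau G$ are bounded by the first integral on the right of \eqref{flat}. The other terms form its left side.
\end{proof}

In our applications, either $\varphi(\tau_1)=0$ or $\tau_1$ corresponds to $t=0$. By Lemma \ref{l:prod}, the last term of \eqref{flat} is then at most
\begin{equation}\label{init}
C\lambda^{2/5}\|u_0\|_{L^5}\|\varphi\|_{\cW},
\end{equation}
where the norm of $u_0$ is taken over the region corresponding to $\cO$.

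\subsection{A gain of integrability in space}

We introduce the scale invariant quantity
\[
A_r(z)=r^{-9/10}\|u\|_{L^5_tL^2_x(Q_r(z))}.
\]

\begin{proposition}\label{p:wall}
Let $z_0=(t_0,x_0)\in(0,T]\times\R^3$ and $r\leqslant h_*(z_0)/4$. With all cylinders centred at $z_0$,
\begin{multline}\label{wall}
\|u\|_{L^5(Q_{r/40})}\leqslant C\big(r+\|u\|_{L^5(Q_r)}\big)\|u\|_{L^5(Q_r)}+CA_r(z_0)\\
+Cr^{2/5}\big(\|u_0\|_{L^5(B(x_0,r))}+\eps\big).
\end{multline}
The last $\eps$ can be omitted if $Q_r$ meets no solid.
\end{proposition}

\begin{proof}
The part of $Q_r$ inside the solids contributes at most $C\eps r$, so we only consider the fluid part. We take $\lambda=r$ and $\tau_1=\max\{-1,-t_0/r^2\}$. During $I$ the rescaled solids move by at most $C\eps r$.

Suppose first that $\dist(x_0,\partial F(t_0))\geqslant r/10$. Then $B(x_0,r/20)$ stays in a solid or stays in the fluid, and only the latter case matters. We let $\cO$ be a ball of radius $1/20$ in the middle of $\Sigma$, and $\Phi$ the translation taking it to the rescaled ball. We fix $\chi\in C_c^\infty(\cO)$ equal to $1$ on the concentric ball of radius $1/40$.

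Otherwise there is $x_1\in\partial F(t_0)$ with $|x_1-x_0|<r/10$, and $Q_r$ meets only one solid. We use the frame of (H) at $x_1$. We set $\cO=B(0,1/2)\cap\Sigma$ and $\Phi(\tau,y)=(y',y_3+\widetilde g(\tau,y'))$, where $\widetilde g$ is the rescaled graph. We fix $\chi\in C_c^\infty(B(0,1/2))$ equal to $1$ on $B(0,1/4)$.

In both cases \eqref{graph} gives $|G-I_3|\leqslant Cr$ and \eqref{Phi} with $\mu=Cr$. The image of $I\times\cO$ lies in $Q_r$, and the image of $\{\chi=1\}$ contains the fluid part of $Q_{r/40}$.

Let $\|f\|_{5/4}=1$ and let $(w,\varpi)$ solve \eqref{dual}, with $\int_\cO\varpi=0$. Let $\mathcal B$ be the Bogovskii operator of $\cO$. It is a right inverse of the divergence on functions of mean zero. It is bounded from $L^{5/4}$ to $W^{1,5/4}_0$ and from $W_0^{1,2}$ to $W_0^{2,2}$; see \cite[Section III.3]{Ga}. Since $\chi w$ vanishes on $\partial\cO$, the function $\nabla\chi\cdot w=\dv(\chi w)$ has mean zero. We set
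\[
b=\mathcal B(\nabla\chi\cdot w),\qquad\theta=1+\tau,\qquad\varphi=\theta(\chi w-b),\qquad q=\theta\chi\varpi.
\]
Then $\varphi$ is solenoidal and $-\partial_\tau\varphi-\Delta\varphi+\nabla q=\theta\chi f+f_1$, where
\[
f_1=b-\chi w+\theta\big(\partial_\tau b+\Delta b-2(\nabla\chi\cdot\nabla)w-(\Delta\chi)w+\varpi\nabla\chi\big).
\]
We have $W^{1,5/4}(\cO)\subset L^2(\cO)$. Applying this embedding to $w$, $\nabla w$, $\varpi$ and $\partial_\tau b$, we get
\[
\|f_1\|_{L^{5/4}(I;L^2(\cO))}+\|\varphi\|_{\cW}+\|q\|_{L^{5/4}(I;W^{1,5/4})}\leqslant C.
\]
Hence
\[
\Big|\iint\theta\chi v\cdot f-\iint v\cdot\cL(\varphi,q)\Big|\leqslant C\|v\|_{L^5(I;L^2)}+Cr\|v\|_5.
\]
By Lemma \ref{l:flat}, Lemma \ref{l:prod}, the trace inequality and \eqref{init},
\[
\Big|\iint v\cdot\cL(\varphi,q)\Big|\leqslant C\|v\|_5^2+Cr\|v\|_5+C\eps r+Cr^{2/5}\|u_0\|_{L^5(B(x_0,r))}.
\]
The term $C\eps r$ is absent if $\Gamma$ is empty. Taking the supremum over $f$ bounds $\|\theta\chi v\|_5$ and yields \eqref{wall}.
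\end{proof}

\section{Estimates in a narrow gap}\label{s:gap}

The energy alone only gives $A_r\leqslant\eps r^{-1/2}$. The next result removes the factor $r^{-1/2}$ when $r$ is comparable to the width of a gap. It is the main step of the paper.

\begin{proposition}\label{p:gap}
There exists an absolute constant $\delta>0$ with the following property. Assume that $M=M(s)\leqslant\delta$, and let $z_0=(t_0,x_0)\in(0,s]\times\R^3$ satisfy $h=h(z_0)<h_0$. Then
\begin{equation}\label{gap}
A_{h/4}(z_0)\leqslant C\beta^{3/5}M+C\eps/\beta\qquad\text{for all }\beta\in(0,1).
\end{equation}
\end{proposition}

\subsection{A solenoidal cut-off}

For $e\in\{e_1,e_2\}$ we write $Dw(y)=w(y+e)-w(y)$. The adjoint operator is $D^*w(y)=w(y-e)-w(y)$. Let $B'_R$ be the disc of radius $R$ in $\R^2$. For $R\geqslant8$ let $\chi=\chi(y')\in C_c^\infty(B'_{2R})$ satisfy $0\leqslant\chi\leqslant1$, $\chi=1$ on $B'_R$ and $|\nabla^k\chi|\leqslant C_kR^{-k}$.

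The correction needed to make $\chi w$ solenoidal is not small for large $R$. Its differences, however, are small.

\begin{lemma}\label{l:cut}
Let $w\in\cW$ be solenoidal. There exists $\widehat w\in\cW$, vanishing for $|y'|\geqslant2R+1$, such that $\chi Dw+\widehat w$ is solenoidal and $\|\widehat w\|_{\cW}\leqslant CR^{-1}\|w\|_{\cW}$.
\end{lemma}

\begin{proof}
The flux $j=\int_0^1w'\,dy_3$ is solenoidal in $\R^2$, because $w_3=0$ on $\partial\Sigma$. Thus $j=\nabla^\perp\psi$, where we normalize $\psi(\tau,\cdot)$ to have mean zero on $B'_{3R}$. With $p(y_3)=6y_3(1-y_3)$, set
\[
w^1=p\,\psi\,(\nabla^\perp\chi,0),\qquad w^2=-e_3\int_0^{y_3}\nabla\chi\cdot(w'-pj).
\]
Both fields vanish on $\partial\Sigma$, since $p(0)=p(1)=0$ and $\int_0^1p=1$. We have $\dv w^1=-p\,j\cdot\nabla\chi$. Therefore $\chi w+w^1+w^2$ is solenoidal, and so is
\[
D(\chi w+w^1+w^2)=\chi Dw+\widehat w,\qquad\widehat w=(D\chi)\,w(\cdot+e)+Dw^1+Dw^2.
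\]
The first and third terms of $\widehat w$ clearly satisfy the bound. By Poincar\'e's inequality, $\psi$ and $\partial_\tau\psi$ are bounded in $L^{5/4}(I\times B'_{3R})$ by $CR\|w\|_{\cW}$. Hence
\[
\|Dw^1\|_{\cW}\leqslant\|\partial_ew^1\|_{\cW}=\big\|p\,(\partial_e\psi\,\nabla^\perp\chi+\psi\,\partial_e\nabla^\perp\chi)\big\|_{\cW}\leqslant CR^{-1}\|w\|_{\cW}.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{p:gap}}

The solid part of $Q_{h/4}(z_0)$ contributes at most $C\eps h$ to \eqref{gap}. We estimate the fluid part.

\smallskip
\emph{Step 1: flattening the gap.} At time $t_0$, let $S_a$ be a solid nearest to $x_0$, and let $S_b$ be another solid, at distance $h$ from $x_0$. If $x_0$ lies in $S_a$ at depth at least $h/3$, then $Q_{h/4}(z_0)$ contains no fluid. Otherwise, take the frame of (H) at a point of $\partial S_a$ nearest to $x_0$. In this frame $x_0=(0,0,\ell)$ with $-h/3<\ell\leqslant h$.

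There is a point of $\partial S_b$ within $2h$ of the origin. By Lemma \ref{l:geo}(2), its normal is $-e_3+O(\sqrt h)$. Near the origin we thus have $S_a=\{x_3<g_a\}$ and $S_b=\{x_3>g_b\}$. Both functions satisfy \eqref{graph}, and
\begin{equation}\label{slope}
|\nabla g_a|+|\nabla g_b|\leqslant C\big(\sqrt h+|x'|+|t-t_0|\big).
\end{equation}
By Lemma \ref{l:geo}(3), the region between the two graphs is filled by the fluid. The width $\lambda=g_b(t_0,0)$ satisfies $\lambda-\ell\geqslant h$ and $\lambda\leqslant2h+Ch^{3/2}$. So $2h/3\leqslant\lambda\leqslant3h$.

We rescale by $\lambda$ and set
\[
L=\lambda^{-1/2},\qquad R=\kappa L,
\]
where $\kappa\in(0,1/3)$ is a small absolute constant chosen in Step 2. If $\beta R<8$, then $A_{h/4}\leqslant CL\eps\leqslant C\eps/(\kappa\beta)$ and we are done. We therefore assume $\beta R\geqslant8$. With $\widetilde g_a,\widetilde g_b$ the rescaled graphs, let
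\[
\tau_1=\max\{-R,-t_0/\lambda^2\},\qquad\cO=B'_{3R}\times(0,1),\qquad\Phi=\big(y',\,\widetilde g_a+y_3(\widetilde g_b-\widetilde g_a)\big).
\]
By \eqref{slope}, the slopes of $\widetilde g_a,\widetilde g_b$ are $O(1/L)$ on $I\times B'_{3R}$. The derivatives listed in \eqref{graph} become $O(1/L^2)$ after rescaling. Since $\widetilde g_b-\widetilde g_a=1$ at $(\tau,y')=(0,0)$, it follows that
\[
|G-I_3|\leqslant C\kappa,\qquad\text{and \eqref{Phi} holds with }\mu=C/L\leqslant C/R.
\]
Every point in the image of $I\times\cO$ is at distance at least $c\lambda$ from one of $S_a,S_b$, and at least $c$ from every other solid. Hence $h_*\geqslant c\lambda$ there. Lemma \ref{l:cover} and \eqref{small} give
\begin{equation}\label{cells}
\|v\|_{L^5(K)}\leqslant CM\ \text{ for each cell }K,\qquad\sup_{\tau\in I}\|v(\tau)\|_{L^2(\Sigma)}\leqslant CL\eps.
\end{equation}

\smallskip
\emph{Step 2: differences along the gap.} Let $\gamma\in(0,1)$ be a second small constant. Set
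\[
\theta(\tau)=e^{\gamma\tau}(1+\tau/R),\qquad Z=\|\theta\chi D^*v\|_5,\qquad Y=\|e^{\gamma\tau}v\|_5.
\]
Then $\theta'=\gamma\theta+e^{\gamma\tau}/R$. Summing \eqref{cells} over the cells gives $Y\leqslant C_\gamma MR^{2/5}$. We claim that
\begin{equation}\label{Z}
Z\leqslant C(M+\eps)R^{-3/5}.
\end{equation}

Let $\|f\|_{5/4}=1$, let $(w,\varpi)$ solve \eqref{dual}, and let $\widehat w$ be given by Lemma \ref{l:cut}. We use the test pair
\[
\varphi=\theta(\chi Dw+\widehat w),\qquad q=\theta\chi D\varpi.
\]
Note that $\|D\varpi\|_{5/4}\leqslant\|\nabla\varpi\|_{5/4}\leqslant C$. Each derivative of $\chi$ is $O(1/R)$, so Lemma \ref{l:cut} gives
\begin{equation}\label{Lphi}
\cL(\varphi,q)=\theta\chi\,\cL(Dw,D\varpi)-\gamma\theta\chi\,GDw+e^{\gamma\tau}f_2,\qquad\|f_2\|_{5/4}\leqslant C/R.
\end{equation}
We now move $D$ onto $v$. If $\alpha$ is any coefficient of $\cL$ or $\cN$, then for every function $\zeta$,
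\begin{equation}\label{leib}
D^*(\chi\alpha\zeta)=\chi\alpha\,D^*\zeta+D^*(\chi\alpha)\,\zeta(\cdot-e),\qquad|D^*(\chi\alpha)|\leqslant C/R.
\end{equation}
From \eqref{Lphi} and \eqref{leib} we obtain
\[
\iint v\cdot\cL(\varphi,q)=\iint\theta\chi\,D^*v\cdot\cL(w,\varpi)+O(\gamma Z+Y/R).
\]
Since $\|\cL(w,\varpi)-f\|_{L^{5/4}(I\times\cO)}\leqslant C\kappa$, this yields
\begin{equation}\label{lin}
\Big|\iint v\cdot\cL(\varphi,q)-\iint\theta\chi\,D^*v\cdot f\Big|\leqslant C(\kappa+\gamma)Z+CY/R.
\end{equation}

For the convective term we use \eqref{leib} with $\zeta=v\otimes v$, together with
\[
|D^*(v\otimes v)|\leqslant(|v|+|v(\cdot-e)|)\,|D^*v|.
\]
Lemma \ref{l:prod} and \eqref{cells} then give
\begin{equation}\label{nonlin}
\begin{aligned}
\Big|\iint(v\otimes v):\cN\varphi\Big|&\leqslant C\iint(|v|+|v(\cdot-e)|)\,\theta\chi|D^*v|\,|\nabla w|\\
&\quad+C\iint e^{\gamma\tau}\Big(R^{-1}|v(\cdot-e)|^2|\nabla w|+|v|^2|\nabla\widehat w|\Big)\\
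&\leqslant CMZ+CMY/R.
\end{aligned}
\end{equation}

It remains to bound the right side of \eqref{flat}. Its first term is at most $CY/R$, by Lemma \ref{l:prod} and $M\leqslant1$. By the H\"older and trace inequalities, its second term is at most
\[
C\eps\lambda\|e^{\gamma\tau}\|_{L^5(I\times\Gamma)}\leqslant C_\gamma\eps\lambda R^{2/5}.
\]
Since $\theta(-R)=0$, its third term is at most $C\eps\lambda^{2/5}$, by \eqref{init}. As $\lambda\leqslant R^{-2}$, the last two bounds do not exceed $C_\gamma\eps R^{-3/5}$.

We combine \eqref{flat}, \eqref{lin} and \eqref{nonlin}, and take the supremum over $f$. The result is
\[
Z\leqslant C(\kappa+\gamma+M)Z+C_\gamma(M+\eps)R^{-3/5},
\]
where $C$ is independent of $\kappa$ and $\gamma$. We fix $\kappa,\gamma,\delta$ so that $C(\kappa+\gamma+\delta)\leqslant1/2$. Since $Z$ is finite, \eqref{Z} follows, for both $e=e_1$ and $e=e_2$.

\smallskip
\emph{Step 3: comparison with the average.} Let $(v_k)_{k\in\mathbb Z^2}$ be a family of vectors and let $n\geqslant1$. Morrey's inequality for $W^{1,5}$ on the square $[-n,n]^2$, applied to the piecewise affine interpolant, gives
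\[
|v_0|\leqslant Cn^{3/5}\Big(\sum_{|k|_\infty\leqslant n}\ \sum_{e=e_1,e_2}|v_{k-e}-v_k|^5\Big)^{1/5}+\frac Cn\Big(\sum_{|k|_\infty\leqslant n}|v_k|^2\Big)^{1/2}.
\]
We take $n=\lfloor\beta R/4\rfloor$ and $v_k=v(\tau,y+k)$, where $\tau\in I_1=I\cap(-1,0)$ and $y\in K_0=(-\frac12,\frac12)^2\times(0,1)$. At the points $(\tau,y+k)$ with $|k|_\infty\leqslant n$ we have $\chi=1$ and $\theta\geqslant c$. We take the norm in $L^5(I_1;L^2(K_0))$, and use \eqref{Z} and \eqref{cells}:
\[
\|v\|_{L^5(I_1;L^2(K_0))}\leqslant C(n/R)^{3/5}(M+\eps)+CL\eps/n\leqslant C\beta^{3/5}M+C\eps/\beta.
\]
Since $h/4<\lambda/2$, the image of $I_1\times K_0$ contains the fluid part of $Q_{h/4}(z_0)$. This proves \eqref{gap}. \qed

\subsection{Proof of Theorem \ref{t:apriori}}\label{ss:end}

Assume that $M=M(s)\leqslant\delta$. Let $z\in(0,s]\times\R^3$ and $r=h_*(z)/4$. On $Q_r(z)$ we have $h_*\geqslant h_*(z)/2$, so Lemma \ref{l:cover} gives $\|u\|_{L^5(Q_r(z))}\leqslant CM$. If $h(z)\geqslant h_0$, then $A_r(z)\leqslant Ch_0^{-1/2}\eps$. Otherwise \eqref{gap} applies. Inserting these bounds in \eqref{wall} and taking the supremum over $z$, we get
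\[
M\leqslant C(h_0+M+\beta^{3/5})M+C(\beta^{-1}+h_0^{-1/2})\eps.
\]
We fix $h_0$ and $\beta$, and decrease $\delta$, so that $C(h_0+\delta+\beta^{3/5})\leqslant1/2$. Then, with an absolute constant $C_1$,
\begin{equation}\label{boot}
M(s)\leqslant\delta\quad\Longrightarrow\quad M(s)\leqslant C_1\eps.
\end{equation}

For $s<s'$, we split each cylinder at time $s$ and apply Lemma \ref{l:cover} to its earlier part. This gives
\[
M(s')\leqslant C_2M(s)+\|u\|_{L^5((s,s')\times\R^3)}.
\]
A strong solution belongs to $L^5((0,T)\times\R^3)$. We can thus divide $[0,T]$ into finitely many intervals on which the last norm is at most $\delta/2$. If $C_1C_2\eps_1\leqslant\delta/2$, induction and \eqref{boot} give $M(T)\leqslant C_1\eps$. Finally, $h_*\geqslant h_0h(z)/2$ on $Q_{h(z)/4}(z)$, so Lemma \ref{l:cover} gives \eqref{main}. \qed

\section{Global in time existence and uniqueness}\label{s:global}

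\subsection{Local solutions and proof of Theorem \ref{t:main}}

In view of Section \ref{s:weak}, we allow additional forces and torques in Newton's laws. They are assumed to be locally Lipschitz functions of the positions and velocities of the bodies, defined for separated configurations. The next result follows from the method of \cite{T,CT}. We include the argument because we need several bodies and the $L^5$ criterion.

\begin{proposition}\label{p:local}
Every separated initial configuration and every $u_0\in V(0)$ give a unique maximal strong solution. If $T_*<\infty$, $E$ is bounded and $u\in L^5((0,T_*)\times\R^3)$, then $d(t)\to0$ as $t\to T_*$.
\end{proposition}

\begin{proof}
Fix a separated configuration $\mathbf c_*$. The constants in this proof depend on it. For configurations $\mathbf c$ near $\mathbf c_*$ there are volume preserving diffeomorphisms $X_{\mathbf c}$, smooth in $\mathbf c$, with $X_{\mathbf c_*}=\mathrm{id}$. They equal the corresponding rigid displacement near each body, and the identity outside a small neighbourhood of the bodies. To construct them, cut off vector potentials of the rigid fields generating the displacements, and take the time-one flow of the curl.

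Set $U=(\nabla X_{\mathbf c(t)})^{-1}u\circ X_{\mathbf c(t)}$ and $\Pi=\pi\circ X_{\mathbf c(t)}$. The system becomes the linear Stokes--rigid body system in the fixed configuration $\mathbf c_*$, with source terms. Those in Newton's laws are locally Lipschitz functions of $(\mathbf c,\mathbf c')$. The one in the fluid is a polynomial in $\mathbf c',U,\nabla U,\nabla^2U,\nabla\Pi$, with coefficients smooth in $\mathbf c$. It is bounded by
\begin{equation}\label{source}
C|\mathbf c-\mathbf c_*|\,(|\nabla^2U|+|\nabla\Pi|)+C(1+|\mathbf c'|+|U|)(|U|+|\nabla U|).
\end{equation}

The linear operator is self-adjoint in $L^2(\rho\,dx)$, being associated with the closed form $2\int\DD U:\DD U'$. Together with elliptic regularity for the Stokes system, this gives maximal $L^2$ regularity. More precisely, on intervals of length $\ell\leqslant1$, the quantity
\[
\mathcal E=\|U\|_{L^\infty H^1(\R^3)}+\|U\|_{H^1L^2(\R^3)}+\|U\|_{L^2H^2(F)}+\|\nabla\Pi\|_{L^2L^2(F)}
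\]
is bounded by a constant times the $H^1$ norm of the initial value plus the $L^2$ norms of the sources. By interpolation, $U$ and $\nabla U$ are bounded in $L^{10/3}_{t,x}$ by $C\mathcal E$. So the $L^2_{t,x}$ norm of \eqref{source} is at most
\begin{equation}\label{source2}
C\Big(\sup|\mathbf c-\mathbf c_*|+\ell^{1/2}(1+\sup|\mathbf c'|)+\|U\|_{L^5_{t,x}}\Big)\mathcal E.
\end{equation}

Take first $\mathbf c_*=\mathbf c(0)$. We have $|\mathbf c'|\leqslant C\mathcal E$ and $\|U\|_{L^5_{t,x}}\leqslant C\ell^{1/5}\mathcal E$. On sets where $\mathcal E$ is bounded, the sources and their Lipschitz constants are therefore $O(\ell^{1/5})$. The contraction principle gives local existence and uniqueness.

For the last claim, the bound on $E$ shows that $\mathbf c'$ is bounded. Hence $\mathbf c(t)$ has a limit $\mathbf c_*$ as $t\to T_*$. Suppose that it is separated. If $t_1$ is close to $T_*$, the bracket in \eqref{source2} is small on every interval $(t_1,t)$ with $t<T_*$. Thus $\mathcal E$ stays bounded as $t\to T_*$. Then $U(t)$ converges in $H^1$ and the solution extends beyond $T_*$, a contradiction.
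\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
By \eqref{energy} and \eqref{eps}, condition \eqref{small} holds for every $T<T_*$. Theorem \ref{t:apriori} gives \eqref{main}.

Suppose that $T_*<\infty$ and that $d(t)$ does not tend to $0$. Since $d$ is Lipschitz, $d$ and $h_*$ have positive lower bounds on $[0,T_*)$. By Proposition \ref{p:local}, we reach a contradiction once we show that $u\in L^5((0,T_*)\times\R^3)$. If $\Omega$ is bounded, this follows from \eqref{main} by a finite covering.

If $\Omega=\R^3$, fix a small $r\leqslant\inf h_*/4$. For $T<T_*$, cover $(0,T)\times\R^3$ by a grid of cylinders $Q_{r/40}(z_k)$ with $z_k\in(0,T]\times\R^3$, such that the overlap of the $Q_r(z_k)$ is bounded by an absolute constant. The number of those meeting a body is bounded independently of $T$. Moreover $\sum_kA_r(z_k)^5\leqslant C_r\int_0^T\|u\|_{L^2}^5$. Summing the fifth powers of \eqref{wall} and using \eqref{main}, we obtain
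\[
\|u\|^5_{L^5((0,T)\times\R^3)}\leqslant C(r+\eps)^5\|u\|^5_{L^5((0,T)\times\R^3)}+C',
\]
with $C'$ independent of $T$. The first term is absorbed if $r$ and $\eps_0$ are small.
\end{proof}

\begin{remark}\label{r:forces}
The proof applies unchanged with the additional forces, as long as \eqref{small} holds with $\eps\leqslant\eps_0$.
\end{remark}

\subsection{Proof of Theorem \ref{t:balls}}

By Theorem \ref{t:main}, it suffices to exclude collisions. We use the multiplier method of Hillairet and Takahashi \cite{H,HT1}; for several bodies see \cite{Sa,HS}. We claim no novelty for this step. The constants may now depend on the solution.

Suppose that $T_*<\infty$. The configuration converges as $t\to T_*$. Consider the pairs $\{i,j\}$ in contact at $T_*$. Their contact points $x_{ij}$ are distinct, by Lemma \ref{l:geo}(3). We work with $t$ close to $T_*$.

\smallskip
\emph{The multiplier.} In case (a) set $b_i=a_i$. In case (b) put the origin at the centre of $\Omega$ and set $b_1=-a_1$, $b_0=0$. Consider one pair, and let $d_{ij}(t)$ be its distance. Let $e_3$ be the unit vector along the line of centres which points across the gap from $S_j$ to $S_i$. Let $c_{ij}(t)=c_{ji}(t)$ be the midpoint of the gap on this line. In both cases $b_i-b_j=\alpha e_3$, where $\alpha\geqslant c$ is an affine function of $d_{ij}$.

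In coordinates with origin $c_{ij}$, the gap is
\[
\mathcal G=\{|x'|<r_1,\ g_j<x_3<g_i\},\qquad H=g_i-g_j=d_{ij}+k(|x'|),\qquad cr^2\leqslant k(r)\leqslant Cr^2,
\]
for a small fixed $r_1$. Let $P(s)=3s^2-2s^3$ on $[0,1]$, extended by $0$ on the left and by $1$ on the right. Put $P_{ij}=P((x_3-g_j)/H)$ and $P_{ji}=1-P_{ij}$.

Choose fixed cut-offs $\zeta_{ij}=\zeta_{ji}$ with small disjoint supports, equal to $1$ near $x_{ij}$. We take $r_1$ so small that $\zeta_{ij}=1$ near $\mathcal G$. Let $\zeta$ be their sum over all pairs. For $i\geqslant1$ choose a fixed $\chi_i^0\in C_c^\infty(\R^3)$ which, on the support of $1-\zeta$, equals $1$ near $\overline{S_i(T_*)}$ and $0$ near the other solids. In the fixed frame, define
\begin{gather*}
\chi_i=\sum_j\zeta_{ij}P_{ij}+(1-\zeta)\chi_i^0,\qquad
\Psi_i=\frac12b_i\times x-\frac12\nabla\sum_j\zeta_{ij}\,(b_i\times c_{ij})\cdot x,\\
\varphi=\curl\sum_{i\geqslant1}\chi_i\Psi_i .
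\end{gather*}
This field is solenoidal, compactly supported, locally Lipschitz for $t<T_*$, and equal to $b_i$ in $S_i$. Outside the gaps, it is bounded together with its first derivatives, uniformly in $t$. In the coordinates of a gap it reads
\[
\varphi=b_j+\alpha\Big(-\tfrac12x'\,\partial_3P_{ij},\ P_{ij}+\tfrac12x'\cdot\nabla'P_{ij}\Big).
\]
Since $|x'|\leqslant CH^{1/2}$ and the velocities of the bodies are bounded, we have in $\mathcal G$
\[
|\varphi|\leqslant CH^{-1/2},\qquad|\partial_t\varphi|+|\nabla\varphi|\leqslant CH^{-3/2},\qquad|\nabla'\varphi|+|\partial_3\varphi_3|\leqslant CH^{-1}.
\]

\smallskip
\emph{The inertial terms.} Testing \eqref{sys} with $\varphi$ gives
\begin{equation}\label{mult}
\frac{d}{dt}\int\rho u\cdot\varphi+\int\nabla u:\nabla\varphi=\int\rho u\cdot(\partial_t\varphi+(u\cdot\nabla)\varphi)+\int(\rho-1)\bg\cdot\varphi.
\end{equation}
The field $\varphi$ is bounded in $L^2$, so $\int\rho u\cdot\varphi$ is bounded. On each vertical segment of $\mathcal G$ we have $|u|^2\leqslant C+CH\int|\nabla u|^2dx_3$. Since $\int H^{-1/2}dx'\leqslant C$, the right side of \eqref{mult} is $O(1+\|\nabla u\|_{L^2}^2)$.

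\smallskip
\emph{The viscous term.} Set $\Lambda=1+\sum|\log d_{ij}|$, the sum being over the pairs. Then $\int H^{-1}dx'\leqslant C\Lambda$. Up to $O(\Lambda+\|\nabla u\|_{L^2}^2)$, the viscous term is therefore the sum over the gaps of
\[
\int_{\mathcal G}\partial_3u'\cdot\partial_3\varphi'=3\alpha\int\frac{x'}{H^2}\cdot\big(u'|_{x_3=g_i}+u'|_{x_3=g_j}\big)\,dx'-6\alpha\int_{\mathcal G}\frac{x'\cdot u'}{H^3}.
\]
In the first integral, the values of $u'$ at $x'=0$ contribute nothing, by oddness. The rest is $O(\int|x'|^2H^{-2}dx')=O(\Lambda)$. By incompressibility, the outward flux of $u$ through $\mathcal G\cap\{|x'|=r\}$ equals $-\pi r^2d_{ij}'$. The second term thus equals $K_{ij}(d_{ij})d_{ij}'$, where
\[
K_{ij}(d)=6\pi\alpha\int_0^{r_1}\frac{r^3\,dr}{(d+k(r))^3}\geqslant\frac cd\qquad\text{for small }d.
\]
We integrate \eqref{mult} from a fixed time $t_1$ and use \eqref{energy}. This gives
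\[
\Lambda(t)\leqslant C+C\int_{t_1}^t\Lambda.
\]
By Gronwall's lemma $\Lambda$ is bounded, which contradicts $d(t)\to0$. \qed

\section{Continuation beyond collisions}\label{s:weak}

In this section we prove Theorem \ref{t:weak}. The compactness argument relies on the following lemma, which holds whether or not the solids touch.

\begin{lemma}\label{l:curl}
If $v\in V(t)$ and $\curl v=0$ in $F(t)$, then $v=0$.
\end{lemma}

\begin{proof}
We have $\curl v=2\sum_k\omega_k\mathbf 1_{S_k}$, where $\omega_k$ is the angular velocity of $v$ in $S_k$ and $\omega_0=0$. Taking the divergence, we get $\sum_k\omega_k\cdot\nabla\mathbf 1_{S_k}=0$ in the sense of measures.

Suppose that some $\omega_i$ equals $\omega\neq0$. Let $S$ be the union of the bodies whose angular velocity is $\omega$. If $S_j\subset S$ and $S_k\not\subset S$, the two traces of $v$ agree almost everywhere on $\partial S_j\cap\partial S_k$. Two different rigid fields agree at most on a line, so this set has zero area. The measure $\omega\cdot\nabla\mathbf 1_S$ is therefore singular with respect to the remaining terms of the sum, and it must vanish. Then $\mathbf 1_S$ is invariant under translations along $\omega$, which is impossible since $S$ is bounded.

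Hence $\curl v=0$ and $\dv v=0$ in $\R^3$, so $v=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:weak}]
We may assume $\eps>0$.

\smallskip
\emph{Step 1: approximate solutions.} For small $\eta>0$, replace each initial solid, including $S_0$, by the set of its points at distance more than $\eta$ from its boundary. The new configuration is separated and $u_0$ is still admissible. The boundaries converge in $C^3$ as $\eta\to0$, so the new solids satisfy (H) with unit of length $1/2$.

Let $U_i$ be the velocity of the $i$-th solid, extended to $\R^3$ as a rigid field, with $U_0=0$. We add friction forces and torques. Their power on rigid virtual velocities $(\Xi_i)$, with $\Xi_0=0$, is
\begin{equation}\label{friction}
-\eta\sum_{0\leqslant i<j\leqslant N}d_{ij}^{-2}\int_\Omega(U_i-U_j)\cdot(\Xi_i-\Xi_j),
\end{equation}
where $d_{ij}$ is the distance between the two solids. These forces are of the type allowed in Section \ref{s:global}. They add the nonnegative term
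\[
\eta\sum_{i<j}\int_0^td_{ij}^{-2}\|U_i-U_j\|^2_{L^2(\Omega)}
\]
to the left side of \eqref{energy}. Thus \eqref{small} holds with $2\eps$ in place of $\eps$, for small $\eta$.

We have $|d_{ij}'|\leqslant C_\Omega\|U_i-U_j\|_{L^2(\Omega)}$. So $(\log d_{ij})'$ is square integrable, and no collision occurs in finite time. We rescale by the factor $2$ and decrease $\eps_0$. By Remark \ref{r:forces}, the strong solution $u^\eta$ is global. After a covering, it satisfies \eqref{main} with its own length scale $h^\eta$ and an absolute constant.

\smallskip
\emph{Step 2: compactness.} The fields $u^\eta$ have supports in a fixed ball and are bounded in $L^\infty L^2\cap L^2H^1$. The velocities of the bodies are uniformly bounded. Along a sequence $\eta\to0$, the motions converge locally uniformly to Lipschitz rigid motions, and $u^\eta$ converges weakly to a field $u$. The limit solids are disjoint, and $u$ equals their velocity inside them. The densities converge almost everywhere. We claim that $u^\eta\to u$ strongly in $L^2((0,T)\times\R^3)$ for every $T$.

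Let $B$ be a ball whose closure lies in $F(t)$ for all $t$ in a compact interval, and let $\psi\in C_c^\infty(B)^3$. By the fluid equation, the functions $t\mapsto\int u^\eta\cdot\curl\psi$ are uniformly Lipschitz on that interval for small $\eta$. By a diagonal argument, we may assume that $\curl u^\eta(t)$ converges in $\mathcal D'(F(t))$ for every $t$.

Fix $t$. All weak $H^1$ limit points of $u^\eta(t)$ belong to $V(t)$ and have the same curl in $F(t)$. By Lemma \ref{l:curl} there is at most one. For $A,\alpha>0$, consider the set of times $t\in(0,T)$ at which
\[
\|u^\eta(t)\|_{H^1}\leqslant A,\qquad\|u^{\eta'}(t)\|_{H^1}\leqslant A,\qquad\|u^\eta(t)-u^{\eta'}(t)\|_{L^2}>\alpha.
\]
By Rellich's theorem, its indicator function tends to $0$ pointwise as $\eta,\eta'\to0$. Hence its measure tends to $0$. The times at which one of the first two bounds fails have measure $O(A^{-2})$. So $(u^\eta)$ is Cauchy in measure, with values in $L^2$. Since it is bounded in $L^\infty L^2$, the claim follows.

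\smallskip
\emph{Step 3: passage to the limit.} Let $\varphi$ be a test field as in \eqref{weak}. There is $r>0$ such that, for all $t$, the field $\varphi(t)$ equals a rigid field $\Xi_i(t)$ on the $r$-neighbourhood of $S_i(t)$, with $\Xi_0=0$. For small $\eta$ it is an admissible test field for $u^\eta$.

If two limit solids are at distance less than $r$, then $\Xi_i=\Xi_j$, and their term in \eqref{friction} vanishes. Otherwise the approximate distance is at least $r/2$, and their term is $O(\eta)$. The friction therefore disappears in the limit, and Step 2 gives \eqref{weak}. The energy inequality follows by lower semicontinuity. So does \eqref{main}, because $h^\eta\to h$ locally uniformly.

Finally, $h>0$ at every point of the fluid. Near such a point, $u$ is a weak solution of the Navier--Stokes equations which belongs to the energy class and to $L^5_{t,x}$. By the interior regularity theorems of Struwe \cite{St} and Serrin \cite{Se}, such a solution is locally bounded together with all its space derivatives.
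\end{proof}

\end{document}
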